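# Cyclic algebras over curves over higher local fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be the function field of a curve over a higher dimensional local field $k$. We show that division algebras of prime degree $q$ over $K$ are cyclic, with no hypothesis on roots of unity. If $k=k_1((t_2))\cdots((t_m))$, for a local field $k_1$ of any characteristic, then $q$ is arbitrary. For the other higher local fields we assume that $q$ is not the residue characteristic.

## Introduction

Saltman proved in [S] that a division algebra of prime degree $q\ne p$ over the function field of a $p$-adic curve is cyclic. Brussel gave another proof [B], and Hu treated two dimensional henselian domains [Hu]. Over an arbitrary field, cyclicity is classical for $q\le3$ and was recently proved for $q=5$ by Belmans and Van den Bergh [BV]. For $q\geq7$ it is Albert's open problem (see [ABGV]).

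Here we let the constant field have any dimension. Call $k$ **$m$-local** if there are fields $k=k_m,\dots,k_0$, where each $k_i$ with $i\geq1$ is complete discretely valued with residue field $k_{i-1}$, and $k_0$ is finite or algebraically closed. Consider the condition

$(*)$ *there is no $i\ge2$ with $\operatorname{char}k_i=0$ and $\operatorname{char}k_{i-1}=q$.*

Our result (5.2) is that, under $(*)$, **every division algebra of prime degree $q$ over a field of transcendence degree at most one over $k$ is cyclic.** The condition holds whenever $q\neq\operatorname{char}k_0$. It holds for all $q$ when $k$ is $\mathbb Q_p((t_2))\cdots((t_m))$, $\mathbb F_p((t_1))\cdots((t_m))$, or a finite extension of one of these. The theorem of [S] is the case $m=1$, $k$ $p$-adic, $q\ne p$. We do not settle the case excluded by $(*)$, in which $q=p$ and $k$ is, for example, $\mathbb Q_p\{\{t\}\}$.

The proof in [S] splits the ramification of an algebra, which suffices because a regular model has trivial Brauer group. That fails for $m\ge2$. We instead choose a cyclic splitting field near each point of the Berkovich curve, and deform these until they agree on overlaps.

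The patching we use is due to Harbater, Hartmann and Krashen [HHK] and, on analytic curves, to Mehmeti [M]. The deformations are a form of $R$-equivalence, whose connection with patching appears in [CHHKPS]. Moving from one cyclic presentation to another one slot at a time is the idea of Rost's chain lemma [R]. The invariant $\delta$ of section two is a version of the height of a wild algebra, for which see [T].

Section one contains the gluing theorem. Section two supplies local splitting fields. Sections three and four show that these can be deformed into one another, in the tame and wild cases respectively, and section five finishes the proof. The remainder of this introduction fixes notation.

Degree 2 being trivial, $q$ is an odd prime. For a field $E$ put $H^1(E)=H^1(E,\mathbb Z/q)$. For $\psi\in H^1(E)$ and $g\in E^*$, let $(\psi,g)$ be the cyclic Brauer class. Given $\alpha$ of index dividing $q$, set
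$$S(E)=S(E,\alpha)=\{\psi\in H^1(E):\ \alpha_E=(\psi,g)\text{ for some }g\in E^*\}.$$
We want to show that this set is nonempty.

**Proposition 0.1** (Albert [A], [A1]). *Let $D/E$ be a division algebra of degree $q$ and class $\alpha$.*

*a) If $E(g^{1/q})$ splits $D$, then $\alpha=(\psi,g)$ for some $\psi$.*

*b) If $\operatorname{char}E=q$ and $D$ has a separable maximal subfield with solvable Galois closure, then $D$ is cyclic.*

Say that $\psi_0,\psi_1\in S(E)$ are **joined** if some $\Psi\in S(E(T))$ is unramified at $T=0,1$ and has values $\psi_0,\psi_1$ there. Call $S(E)$ **connected** if any two elements are related by a finite chain of joins.

**Lemma 0.2.** *If $\alpha=(\psi_0,g)=(\psi_1,g)$, then $\psi_0$ and $\psi_1$ are joined. In particular $S(E)$ is connected if $\alpha=0$.*

*Proof.* Put $\phi=\psi_1-\psi_0$, so $(\phi,g)=0$. In characteristic $q$ this says that $\phi$ is the Artin–Schreier character of some $\sum_{i=1}^{q-1}c_i^qg^i$. Add to $\psi_0$ the character of $\sum (Tc_i)^qg^i$.

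Otherwise let $E'=E(\mu_q)$. Then $\phi_{E'}$ is the Kummer character of the norm $N(z)$ of a unit $z$ of $E'[g^{1/q}]$. Let $\Phi$ be the Kummer character of $N(1-T+Tz)$, and take $\Psi=\psi_0+[E':E]^{-1}\operatorname{cor}\Phi$. For the last statement take $g=1$. ∎

Let $D/E$ be a division algebra of degree $q$ and class $\alpha$. A **radical** is an $x\in D\setminus E$ with $x^q\in E$. We say $\psi$ **belongs to** $x$ if $\alpha=(\psi,x^q)$. In that case the cyclic field of $\psi$ has a copy $M\subset D$ on which conjugation by $x$ induces the chosen generator, and $\psi$ belongs to every element of $xM^*$.

Call radicals **equivalent** if they are so under the equivalence relation generated by sharing a character. Every radical has a character, by 0.1. So by 0.2, $S(E)$ is connected if all radicals are equivalent.

**Lemma 0.3.** *Suppose $\zeta\in E$ is a primitive $q$-th root of one and $xy=\zeta yx$ in $D^*$. Then the radicals $x^iy^j$, $(i,j)\not\equiv(0,0)\bmod q$, are all equivalent.*

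*Proof.* The substitutions $(x,y)\mapsto(xy,y)$ and $(x,y)\mapsto(x,yx)$ preserve the relation and the equivalence class of the first entry. They generate $SL_2(\mathbb F_q)$, which is transitive on nonzero vectors. ∎

We use the following facts from [TW]. A henselian valuation $v$ of $E$ extends to $D$ by $v(a)=v(\operatorname{Nrd}a)/q$. Write $\Gamma=\Gamma_E$ and $\Gamma_D$ for the value groups, $\bar E,\bar D$ for the residue rings, and $\operatorname{gr}$ for associated graded rings. The degree
$$[\operatorname{gr}D:\operatorname{gr}E]=[\bar D:\bar E]\,[\Gamma_D:\Gamma]$$
divides $q^2$. If it equals $q^2$ then $D$ is **defectless**, and this is automatic when $\operatorname{char}\bar E\ne q$. The center of $\bar D$ is normal over $\bar E$, and separable subfields of $\bar D$ lift to unramified subfields of $D$. If $\bar D$ is noncommutative it is central of degree $q$, and $D$ is cyclic whenever $\bar D$ is.

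We write $a\approx b$ if $v(a-b)>v(a)$. A basis is **orthogonal** if the value of every linear combination is the least value of its terms.

## Section One: The curve

Let $k$ be complete discretely valued, and let $K$ be the function field of a regular projective curve over $k$. Let $C$ be the associated Berkovich curve and $\mathcal M$ its sheaf of meromorphic functions. Write $K_P$ for the stalk of $\mathcal M$ at $P$.

Each $K_P$ is a henselian valued field [Be, §2]. Its completion $\hat K_P$ is the completion of $K$ at a closed point if $P$ is rigid, and at an absolute value extending that of $k$ otherwise. A henselian field of rank one has the same Galois group as its completion, and its Brauer group injects into that of the completion. Hence $S(K_P)=S(\hat K_P)$.

We need two results of Mehmeti [M, §§2–3].

First, every open cover of $C$ has a **nice** refinement. This is a finite cover by connected affinoid domains $V$ whose boundary points have type 3, such that distinct members meet only in boundary points and no three meet. We call the intersection points **junctions**.

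Second, the refinement can be chosen so that simultaneous factorization holds for all $GL_n$, with respect to the fields $\mathcal M(V)$ and the fields $\hat K_Q$ at the junctions $Q$. Consequently [HHK, §2], a vector space or $\mathbb Z/q$-torsor over $K$ is the same as a family of them over the $\mathcal M(V)$ with identifications at the junctions.

**Theorem 1.1.** *Let $\alpha\in\operatorname{Br}(K)$ have index dividing $q$. Assume that*

*a) $S(K_P)$ is nonempty for every $P\in C$;*

*b) $S(K_Q)$ is connected for every $Q$ of type 3.*

*Then $S(K)$ is nonempty. Moreover, an element of $S(K)$ can be found with prescribed images in $S(K_P)$ at finitely many rigid points $P$.*

*Proof.* By a **section** over $Z\subset C$ we mean a family $\psi_P\in S(K_P)$, $P\in Z$, that is locally induced by elements of $S(\mathcal M(U))$ with $U$ connected and open. Sections on finitely many closed sets glue if they agree on the overlaps.

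By a), each point has a neighborhood carrying a section. Choose the prescribed germ at each prescribed point, and let the neighborhoods of all other points avoid it. After passing to a nice refinement, we have a section $\psi_V$ over each $V$.

Let $Q\in V\cap V'$ be a junction. We claim that $\psi_V$ can be altered, inside an arbitrarily small neighborhood of $Q$, to have the same germ at $Q$ as $\psi_{V'}$. By b) and induction, we may assume the two germs are the values at $0$ and $1$ of some $\Psi\in S(K_Q(T))$.

Choose a small connected open $U\ni Q$, and put $R=\mathcal M(U)$. We may assume that $\Psi$ is an étale cover of $\operatorname{Spec}R[T,1/d]$ with $d(0)d(1)\neq0$, that it splits $\alpha$ over $R(T)$, and that $\Psi(0)$ induces $\psi_V$ on $U\cap V$. The Brauer group of a regular integral scheme injects into that of its function field. Therefore $\Psi(\theta)\in S(R)$ for every $\theta\in R$ with $d(\theta)\ne0$.

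Let $W\subset U$ be an affinoid neighborhood of $Q$. Its boundary is a finite set of nonrigid points. By weak approximation choose $\theta\in K$ close to $0$ at these points and close to $1$ at $Q$. Since the stalks are henselian, $\Psi(\theta)$ has the germ of $\Psi(0)$ at the boundary points of $W$, and the germ of $\Psi(1)$ at $Q$. Replacing $\psi_V$ by $\Psi(\theta)$ on $W\cap V$ proves the claim.

Treating the junctions one at a time, we obtain a section over $C$ with the prescribed germs. On a finer nice cover it is given by elements of $S(\mathcal M(V))$ that agree at the junctions. These patch to some $\psi\in H^1(K)$.

Let $L$ be the Galois algebra of $\psi$, and let $A$ be an algebra of degree $q$ and class $\alpha$. Over each $\mathcal M(V)$, the algebra $A\otimes L$ has a module that is free of rank $q$ over its center. Such a module is unique up to isomorphism over any extension field, so these modules patch. Thus $L$ splits $A$, and $\psi\in S(K)$. ∎

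## Section Two: Cyclicity at a point

In this section $E$ is complete for a real valuation $v$, and $D/E$ is a division algebra of degree $q$.

**Theorem 2.1.** *Suppose $\bar D$ is commutative. Then $D$ is cyclic in each of the following cases:*

*a) $\operatorname{char}\bar E\neq q$;*

*b) $\operatorname{char}E=q$;*

*c) $\operatorname{char}E=0$, $\operatorname{char}\bar E=q$, and $[\bar E:\bar E^q]\le q$.*

For c) we use Newton's method. If $B$ is $D$ or a maximal subfield, put
$$\delta_B=\inf_{0\ne b\in B}\big(v(\operatorname{Trd}b)-v(b)\big),\qquad\delta=\delta_D .$$

**Lemma 2.2.** *In case c), suppose $x\in D^*$ and $\rho>2\epsilon\ge0$ satisfy*

*i) $v(\sum_{i<q}c_ix^i)\le\min v(c_ix^i)+\epsilon$ for all $c_i\in E$;*

*ii) $v(\operatorname{Trd}x^i)\geq iv(x)+\delta+\rho$ for $0<i<q$.*

*Then $D$ contains a radical.*

*Proof.* Put $\|b\|=\min_i(v(b_i)-iv(x)-\delta)$ for $b\in E^{q-1}$. For $v(z)>0$ write
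$$\big(\operatorname{Trd}((x+xz)^i)\big)_{0<i<q}=b^0+\Lambda z+H(z),\qquad \Lambda z=\big(i\operatorname{Trd}(x^iz)\big)_i .$$
Here $\|b^0\|\geq\rho$. The term $H$ is a sum of traces of words in which $z$ occurs at least twice, so
$$\|H(z)-H(z')\|\geq v(z-z')+\min(v(z),v(z')).$$

The norm of the functional $z\mapsto\operatorname{Trd}(az)$, written additively, is exactly $v(a)+\delta$. So i) bounds the transpose of $\Lambda$ from below. By duality for finite dimensional normed spaces, for each $\epsilon'>\epsilon$ there is a linear right inverse $J$ of $\Lambda$ with $v(Jb)\geq\|b\|-\epsilon'$.

Take $2\epsilon'<\rho$. Then $b\mapsto-b^0-H(Jb)$ is a contraction of the ball $\|b\|\geq\rho$. Its fixed point gives $x'=x(1+Jb)\neq0$ with $\operatorname{Trd}(x'^i)=0$ for $0<i<q$. By Newton's identities $x'$ is a radical. ∎

*Proof of 2.1.* Every element of $\bar D$ has degree at most $q$ over $\bar E$. In cases a) and c) the extension $\bar D/\bar E$ is simple, so $[\bar D:\bar E]\le q$. In these cases $\Gamma_D\ne\Gamma$ if $D$ is defectless.

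a) An element with value outside $\Gamma$ generates a totally and tamely ramified subfield. This has the form $E(g^{1/q})$, and 0.1 a) applies.

b) Let $L$ be a separable maximal subfield. If $L$ is unramified, then $\bar L$ is the separable closure of $\bar E$ in the normal extension $\bar D$, so $L$ is cyclic. Otherwise inertia is a nontrivial solvable normal subgroup of the Galois group of the closure of $L$. A transitive group of prime degree with such a subgroup is solvable, so 0.1 b) applies.

c) Suppose first that $D$ is defectless. Then $\delta$ is attained on an orthogonal basis, so $\delta\in\Gamma_D$. Choose $x$ as follows.

- If $\delta\in\Gamma$, take $v(x)\notin\Gamma$.
- If $\delta\notin\Gamma$ and $[\Gamma_D:\Gamma]=q^2$, take $v(x)\notin\Gamma+\mathbb Z\delta$.
- Otherwise take a unit with $\bar x\notin\bar E$.

In each case $1,x,\dots,x^{q-1}$ are orthogonal, and $iv(x)+\delta\notin\Gamma$ for $0<i<q$. The inequalities $v(\operatorname{Trd}x^i)\geq iv(x)+\delta$ are therefore strict, and 2.2 applies with $\epsilon=0$.

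If $D$ is not defectless, some maximal subfield $L=E(u)$ has $\operatorname{gr}L=\operatorname{gr}D$. Take $z\ne0$ with $\operatorname{Trd}(zL)=0$, and $l\in L$ with $l\approx z$. For $b\in L$ we have $\operatorname{Trd}(lb)=\operatorname{Trd}((l-z)b)$. Hence
$$\delta_L\geq\delta+v(l-z)-v(l)>\delta .$$
So ii) holds for all $x\in L^*$ with $\rho=\delta_L-\delta$. It remains to obtain i) with $\epsilon$ arbitrarily small.

Let $\gamma=\sup_{c\in E}v(u-c)$, which is finite, and take $x=u-c$ with $v(x)>\gamma-\epsilon_0$. Let $\beta$ have degree $n<q$ over $E$. Its conjugates over $E$ are also conjugate over $L$, so
$$v(x-\beta)\le v(x-\operatorname{Tr}(\beta)/n)\le\gamma .$$
It follows that $v(x-\beta)\le\min(v(x),v(\beta))+\epsilon_0$. Factoring a polynomial of degree less than $q$ into linear factors gives i) with $\epsilon=(q-1)\epsilon_0$. ∎

## Section Three: Tame junctions

Call $\chi\in H^1(E)$ **flexible** if, for every $u\in E^*$, the multiples $j\chi$ with $j$ prime to $q$ lie in one connected component of $S(E,(\chi,u))$. If $E$ contains a primitive $q$-th root of one, every character is flexible by 0.2 and 0.3. In general, passing from $\chi$ to $j\chi$ is the difficulty that appears in [S] as chilly loops.

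**Lemma 3.1.** *Let $k$ be a field and $\chi\in H^1(k)$. Suppose that for every $j$ prime to $q$, some $\Psi\in S(k(s),(\chi,s))$ is unramified at $0$ and $\infty$ with values $\chi$ and $j\chi$. Then $\chi$ is flexible over every extension of $k$.*

*The hypothesis holds if $k$ is finite of characteristic $p\ne q$, or $p$-adic with $p\neq q$ and $\chi$ unramified, provided $\mu_q\not\subset k$.*

*Proof.* For the first statement substitute $s=uT^q$, and change the coordinate $T$ to move $\infty$ to $1$.

For the second, choose $n>0$ with $nj\equiv1\bmod q$. Put $f=s(1+s)^{n-1}$ and $L=k(s)(f^{1/q})$. If $\nu$ is a discrete valuation of $L$ with $\nu(s)\neq0$, then $\nu(f)$ is $\nu(s)$ or $n\nu(s)$. So $q$ divides $\nu(s)$ for every $\nu$.

Thus $(\chi,s)_L$ is everywhere unramified. It vanishes by class field theory if $k$ is finite, and by [S, 0.9] if $k$ is $p$-adic. By 0.1, $(\chi,s)=(\Psi,f)$ for some $\Psi$. Since $\mu_q\not\subset k$, the character $\Psi$ is unramified at rational points. Comparing residues gives $\Psi(0)=\chi$ and $n\Psi(\infty)=\chi$. ∎

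**Theorem 3.2.** *Let $E$ be henselian with $\operatorname{char}\bar E\ne q$, and assume every unramified character of $E$ is flexible. Let $D/E$ be a division algebra of degree $q$ with $\bar D$ commutative. Then $S(E)$ is connected.*

*Proof.* If $x\approx x'$ are radicals, then $x^q/x'^q=\operatorname{Nrd}(xx'^{-1})$ is a 1-unit and so a $q$-th power. Thus $x$ and $x'$ have the same characters.

Suppose $D$ is totally ramified. Then it is a symbol algebra on generators $x_0,y_0$ whose values span $\Gamma_D/\Gamma$ [TW]. Any radical satisfies $x\approx c\,x_0^iy_0^j$ with $c\in E$. Here $(i,j)\not\equiv(0,0)$, since $x^q$ is not a $q$-th power in $E$. Now apply 0.3.

Otherwise $\alpha=(\chi,u)$ with $\chi$ unramified and $v(u)\notin q\Gamma$. Let $M$ and $x_0$ be the corresponding subfield and radical. Every $\psi\in S(E)$ belongs to a radical $x$ with $v(x)\notin\Gamma$. This is automatic if $\psi$ is unramified, and otherwise we can multiply $x$ by an element of the field of $\psi$. Then $x\approx zx_0^j$ with $z\in M^*$ and $j$ prime to $q$. So $j^{-1}\chi$ belongs to $x$, and is joined to $\psi$ by 0.2. Since $\chi$ is flexible, we are done. ∎

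## Section Four: Wild junctions

Throughout this section $E$ is complete and defectless for a real valuation $w$, with dense value group and residue characteristic $q$. We assume the residue field has a maximally complete valuation, possibly trivial, whose own residue field is finite or algebraically closed. Let $v$ be the composite valuation on $E$. In characteristic $0$ we assume $v=w$. Values refer to $v$ unless we say otherwise.

**Theorem 4.1.** *Any two radicals of a division algebra $D/E$ of degree $q$ are equivalent.*

Let $\zeta$ be a primitive $q$-th root of one in characteristic $0$, and put $\zeta=1$ in characteristic $q$. Set $E'=E(\zeta)$, $D'=D\otimes E'$ and $\Delta=\operatorname{Gal}(E'/E)$. The order of $\Delta$ is prime to $q$, and we write $\langle a\rangle$ for the average of $a\in D'$ over $\Delta$. For a radical $x$, put $L=E(x)$ and $L'=E'(x)$.

A **companion** of $x$ is an $\eta\in D'$ with
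$$x\eta x^{-1}=\zeta\eta+1,\qquad v(\eta)>-v(\zeta-1).$$
The inequality is vacuous in characteristic $q$. The element $y=1+(\zeta-1)\eta$ satisfies $y\approx1$ and $xyx^{-1}=\zeta y$.

Call $\eta$ **stable** if $\Delta$ preserves the field $E'(\eta)$. Its fixed field $M\subset D$ is then cyclic, contains $\langle\eta\rangle$, and gives a character belonging to $x$. Moreover $\eta$ is a companion of each element of $xM^*$. In characteristic $0$, write $\tau\zeta=\zeta^{r_\tau}$ for $\tau\in\Delta$, and choose $n_\tau>0$ with $n_\tau r_\tau\equiv1\bmod q$. Stability then means $\tau y\in E'y^{r_\tau}$ for all $\tau$.

**Lemma 4.2.** *a) If $\eta$ is a companion of $x$, there is a stable companion of value at least $v(\eta)$.*

*b) Let $\eta$ be stable. Let $z=\sum_{j=1}^{q-1}z_j$, where $z_j\in Ex^j$ and $v(z_j)>-v(\zeta-1)$. Then $x$ has a stable companion*
$$\eta*z=\eta+z+R(\eta,z_1,\dots,z_{q-1}).$$
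*Here $R$ is a fixed noncommutative polynomial without constant term, and its coefficients in degree $n$ are integral multiples of $(\zeta-1)^{\max(1,n-1)}$.*

*Proof.* In characteristic $q$ take $R=0$. Assume the characteristic is $0$.

a) Let $\psi'$ be the Kummer character of $f=y^q$, so that $\alpha_{E'}=(\psi',x^q)$. Then $\psi=|\Delta|^{-1}\operatorname{cor}\psi'$ belongs to $x$. Over $E'$ it is the Kummer character of a product $f_1$ of powers of conjugates of $f$. So we obtain a stable $y_1$ with $y_1^q=f_1$. Since $\operatorname{Nrd}(y-1)=f-1$, and likewise for $y_1$, we have $v(y_1-1)\geq v(y-1)$.

b) Let $\theta$ be the automorphism $x\mapsto\zeta x$ of $L'/E'$. Let $N_n=1+\theta+\dots+\theta^{n-1}$ act on $L'^*/E'^*$. It depends only on $n$ modulo $q$ and is invertible for $n$ prime to $q$. For $W\in L'^*$ we have $(yW)^n=y^nN_n(W)$. Hence $yW$ is stable if $\tau W=N_{r_\tau}W$ in $L'^*/E'^*$ for all $\tau$.

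The identity $N_{r_\tau}\tau N_n=N_{r_\tau n}\tau$ shows that the operators $N_{r_\tau}^{-1}\tau=\tau N_{n_\tau}$ define an action of $\Delta$. The norm of $1+(\zeta-1)z/|\Delta|$ for this action is
$$W=\prod_{\tau\in\Delta}\ \prod_{i=0}^{n_\tau-1}\Big(1+\frac{\tau\zeta-1}{|\Delta|}\sum_j(\tau\zeta)^{ij}z_j\Big).$$
So $yW$ is stable. Put $\eta*z=(yW-1)/(\zeta-1)$. The coefficient of $z_j$ is congruent modulo $\zeta-1$ to $|\Delta|^{-1}\sum n_\tau r_\tau\equiv1$. The other assertions about $R$ are visible from the product. ∎

We first dispose of algebras with defect.

**Lemma 4.3.** *Theorem 4.1 holds if $D$ is not defectless for $w$.*

*Proof.* In this proof $\operatorname{gr}$ and $\approx$ refer to $w$. Since $E$ is defectless, $\operatorname{gr}M=\operatorname{gr}D$ for every maximal subfield $M$. Let $x,x'$ be radicals. Multiplying each by an element of a cyclic subfield it normalizes, we may assume that $x\approx x'$ and that the powers $x^i$, $0\le i<q$, are orthogonal. Also $\operatorname{gr}L'=\operatorname{gr}D'$.

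Companions of $x$ exist. This follows from 0.1 a), after dividing $y$ by an element of $L'$ in characteristic $0$. Let $h_0\ge0$ be the infimum of $-w(\eta)$ over all companions. We claim $h_0=0$.

Suppose not. Choose a companion with $h=-w(\eta)$ so close to $h_0$ that
$$c=\min(h,\ w(\zeta-1)-h)>q(h-h_0).$$
Let $a\in E'$ be $\eta^q-\eta$ in characteristic $q$, and $(y^q-1)/(\zeta-1)^q$ in characteristic $0$. In both cases $w(a-\eta^q)\geq w(\eta)$.

The field $L'(a^{1/q})$ is defectless over $L'$, so we may choose $z\in L'$ maximizing $w(a^{1/q}+z)$. Then $w(z)\geq-h$, and $\eta'=\eta+yz$ is a companion. Define $a'$ from $\eta'$ as we defined $a$ from $\eta$.

Orthogonality of the $x^i$ gives $w(\eta z-z\eta)\geq w(z)$. Also $w(q)\geq h$ and $w(y-1)\geq c$. So modulo elements of value at least $-qh+c$,
$$a'\equiv\eta'^q\equiv\eta^q+z^q\equiv a+z^q\quad\text{in }D',\qquad a+z^q\equiv(a^{1/q}+z)^q\quad\text{in }L'(a^{1/q}).$$
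Now $-qh+c>-qh_0\geq w(\eta'^q)$. Choose $l\in L'$ with $l\approx\eta'$. Then $l^q\approx a'\approx(a^{1/q}+z)^q$, and hence $l\approx a^{1/q}+z$. This contradicts the choice of $z$, proving the claim.

By 4.2 a), $x$ has a stable companion with $w(\eta)\geq-h$, where $h>0$ is as small as we like. The minimal polynomial $P$ of $\eta$ has $P'(\eta)$ a unit. So $b=\eta^{q-1}/P'(\eta)$ has trace $1$ and value at least $-(q-1)h$. Applying Hensel's lemma to $N(1+Xb)$ shows that $1+e$ is a norm from $E'(\eta)$ whenever $w(e)>2(q-1)h$. For small $h$ this applies to the 1-unit $x'^q/x^q$. So the character given by $\eta$ also belongs to $x'$. ∎

From now on $D$ is defectless for $w$. It is then defectless for $v$, because the residue field of $w$ is maximally complete. Call a radical **ramified** if $v(x)\notin\Gamma$.

Every radical $x$ is equivalent to a ramified one. Indeed, a cyclic maximal subfield $M$ normalized by $x$ is unramified or totally ramified. In the first case units are norms, so $x$ is already ramified. In the second, $xM^*$ contains a ramified radical.

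**Lemma 4.4.** *Let $x$ be a ramified radical with a stable companion $\eta$. For each $j$ prime to $q$, $x$ is equivalent to a radical with value in $jv(x)+\Gamma$.*

*Proof.* By density there is $z\in Ex$ with $-v(\zeta-1)<v(z)<\min(0,v(\eta))$. Then $\eta*z\approx z$, and so $t=\langle\eta*z\rangle\approx z$. Take $xt^{j-1}$. ∎

Suppose $D$ is not totally ramified. The residue field of $v$ is then finite, and $\alpha=(\chi,u)$ with $\chi$ unramified. The class $(\chi,g)$ depends only on $v(g)$ modulo $q\Gamma$. So a ramified radical $x$ has a multiple of $\chi$ belonging to it, determined by $v(x)+\Gamma$. This unramified character provides a stable companion of value $0$. Hence 4.4 proves 4.1 in this case.

We may now assume $D$ is totally ramified. A **good pair** is a pair $(x,t)$ in $D$ such that $x$ is a radical, $v(x)$ and $v(t)$ form a basis of $\Gamma_D/\Gamma$, and one of the following holds.

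- **Type A:** $t=\langle\eta\rangle\approx\eta$ for a stable companion $\eta$ of $x$ with $v(\eta)<0$. We put $\kappa=1$.
- **Type B:** $1\ne\zeta\in E$ and $xtx^{-1}=\zeta t$. We put $\kappa=0$.

**Lemma 4.5.** *Every ramified radical $x$ is part of a good pair. For any good pair, $\operatorname{gr}D'$ is commutative, and $-\kappa v(t)+\Gamma$ is the unique coset in $\Gamma_D/\Gamma$ such that all elements of $D$ with value in it have nonzero reduced trace.*

*Proof.* Note that $D'$ has an orthogonal basis over $L'$ containing $1$, with values in distinct cosets of $\Gamma_{L'}$.

In characteristic $q$, take a companion and subtract its $L$-component. The result is a companion with value outside $\Gamma_L$.

In characteristic $0$, 0.1 a) gives $y\in D'^*$ with $xyx^{-1}=\zeta y$ and $\tau y\in E'y^{r_\tau}$. If $v(y)\notin\Gamma_{L'}$, comparing values forces all $r_\tau\equiv1$, and $(x,y)$ has type B. Otherwise divide $y$ by its $L'$-component. This gives a companion whose value lies outside $\Gamma_{L'}$ and is the largest possible. By 4.2 a) there is a stable companion $\eta$ of the same value.

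For this $\eta$, write $\tau y=cy^{r_\tau}$. Then $v(c-1)\geq v(y-1)$, and the inequality is strict because $v(y-1)\notin\Gamma_{E'}$. So $\tau y-1\approx r_\tau(y-1)$. That is, $\tau\eta\approx\eta$, and hence $\langle\eta\rangle\approx\eta$.

In either characteristic $v(\eta)\ne0$ and $x\eta x^{-1}-\eta\approx1$, so $v(\eta)<0$. Thus we have type A.

For any good pair $xtx^{-1}\approx t$, so $\operatorname{gr}D'$ is commutative. Let $P$ be the minimal polynomial of $t$. The elements $x^it^j/P'(t)$, $0\le i,j<q$, have values in distinct cosets of $\Gamma$. By Euler's formula, only $t^{q-1}/P'(t)$ has nonzero trace. In type A we have $xtx^{-1}-t\approx1$, so $P'(t)$ is a unit. In type B, $t^{q-1}/P'(t)=1/q$. The last assertion follows. ∎

The next lemma is the main step.

**Lemma 4.6.** *Ramified radicals $x,x'$ with $v(x)\equiv v(x')\bmod\Gamma$ are equivalent.*

*Proof.* After scaling, $x\approx x'$. Complete $x$ to a good pair $(x,t)$. The $q^2$ elements
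$$(xt^i)^jt^{-\kappa}\quad(0\le i<q,\ 0<j<q),\qquad t^j\quad(0\le j<q)$$
have values in distinct cosets of $\Gamma$, so they form an orthogonal basis. Write each $u\in D$ with $v(u)>0$ as
$$u=-\sum_{i,j=1}^{q-1}i\,c_{ij}(xt^i)^jt^{-\kappa}+\sum_{j=0}^{q-1}c_jt^j+d,\qquad d=\sum_{j=1}^{q-1}d_jx^jt^{-\kappa}.$$

Start from $(X,T)=(x,t)$, carrying along the companion $\eta$ in type A. For $i=1,\dots,q-1$ perform these three steps.

1. Replace $X$ by $XT^i$, and put $z=\sum_jc_{ij}X^j$.
2. In type A, replace $\eta$ by $\eta*z$ and $T$ by $\langle\eta*z\rangle$. In type B, replace $T$ by $T(1+z)$.
3. Replace $X$ by $XT^{-i}$.

Finally multiply $X$ on the right by $1+\sum c_jT^j$, and call the result $X(u)$. Each step changes $X$ only by an element of a cyclic subfield that it normalizes. So $X(u)$ is a radical equivalent to $x$. Put $\Phi(u)=X(u)(1+d)$. This is a rational function of $u$, defined over $E$, with $\Phi(0)=x$.

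We claim that for $u\neq u'$ of positive value,
$$v\big(x^{-1}(\Phi(u)-\Phi(u'))-(u-u')\big)>v(u-u').\tag{1}$$
Say that a $D'^*$-valued function $\phi$ has **slope** $\lambda$ if $\lambda$ is $E$-linear, does not decrease values, and
$$v\big(\phi(0)^{-1}(\phi(u)-\phi(u'))-\lambda(u-u')\big)>v(u-u').$$
This implies $\phi(u)\approx\phi(0)$. Since $\operatorname{gr}D'$ is commutative, slopes add under products and change sign under inversion.

Step 2 adds $\sum_jc_{ij}(xt^i)^jt^{-\kappa}$ to the slope of $T$. To see this, note that each term of $z$ has value greater than $\kappa v(t)$. The dependence of $z$ on $X$ therefore contributes only to the error, which settles type B.

In type A we must also consider $R$. Each factor in a monomial of $R$ has value at least $v(t)$, and its variation from $u$ to $u'$ has value at least $v(t)+v(u-u')$. Since $v(t)+v(\zeta-1)>0$, the divisibility in 4.2 b) shows that $R$ contributes only to the error. So the slope of $\eta$ changes as stated, and averaging shows that $T$ has the same slope as $\eta$.

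Steps 1–3 together thus add $-i\sum_jc_{ij}(xt^i)^jt^{-\kappa}$ to the slope of $X$. The last two factors add $\sum c_jt^j+d$. So $\Phi$ has slope the identity, which is (1).

The same estimates hold over a maximal immediate extension $\tilde E$ of $E$, since $D\otimes\tilde E$ is a division algebra with the same orthogonal basis. By (1), the map
$$u\mapsto u+x^{-1}(x'-\Phi(u))$$
strictly contracts the spherically complete ball $v(u)\geq v(x^{-1}x'-1)$. By the ultrametric fixed point theorem [P] it has a fixed point $u$, and $\Phi(u)=x'$.

By (1) the differential of $\Phi$ at $u$ is invertible, so the coordinates of $u$ are algebraic over $E$. As $E$ is henselian and defectless, it has no proper immediate algebraic extension. Hence $u\in D$.

It remains to see that $d=0$. If not, let $d_jx^jt^{-\kappa}$ be its term of least value, and put $n=q-j$. Then
$$x'^n-X(u)^n\approx n\,x^nd ,$$
whose value lies in $-\kappa v(t)+\Gamma$. By 4.5 this difference has nonzero trace. But the $n$-th power of any radical has trace zero. So $d=0$ and $x'=X(u)$. ∎

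*End of the proof of 4.1.* Fix a good pair $(x,t)$. By 4.5 all good pairs have the same type, and in type A their second entries have the same value modulo $\Gamma$. By 4.6 it suffices to show that the equivalence class of $x$ meets every coset of values that contains a ramified radical.

In type B this follows from 0.3. In type A, 4.5 shows that these cosets have the form $jv(x)+iv(t)+\Gamma$ with $j$ prime to $q$. Use 4.4 to reach a radical $x_1$ with value in $jv(x)+\Gamma$. Complete it to a good pair $(x_1,t_1)$ and take $x_1t_1^i$. ∎

## Section Five: The proof

Let $k$ be an $m$-local field satisfying $(*)$, with $m\geq1$. We keep the notation of section one.

**Lemma 5.1.** *If $\alpha\in\operatorname{Br}(K)$ has index dividing $q$ and $Q\in C$ has type 3, then $S(K_Q)$ is connected.*

*Proof.* Put $E=K_Q$. By 0.2 we may assume $\alpha_E$ is the class of a division algebra $D$ of degree $q$. The real valuation of $E$ has dense value group, and its residue field is finite over $k_{m-1}$. Composing with the valuations of $k_{m-1},\dots,k_{i+1}$ gives a henselian valuation on $E$ whose residue field is finite over $k_i$. By $(*)$ there are three cases.

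*Case 1: $\operatorname{char}k_0\ne q$.* Take $i=0$. The residue field is finite or algebraically closed, so $\bar D$ is commutative. If $\mu_q\subset E$, every character is flexible.

Otherwise $k_0$ is finite. Then $E$ contains a finite field or a $p$-adic field with the same residue field as $E$, and every unramified character comes from that subfield. Such a character is flexible by 3.1. In both situations 3.2 applies.

*Case 2: $\operatorname{char}k=q$, or $m=1$ and $\operatorname{char}k_0=q$.* The valuation at $Q$ is an Abhyankar extension of the defectless valuation of $k$. So $K$ is defectless for it [Ku, Theorem 1.1], and so is $\hat K_Q$ [BGR, 3.6.2]. The residue field is $(m-1)$-local, hence maximally complete. Thus 4.1 applies to $\hat K_Q$.

It follows that any two elements of $S(E)$ are related by a chain in which consecutive characters satisfy $\alpha=(\psi,g)=(\psi',g)$ with $g\in\hat K_Q^*$. Norm groups of cyclic extensions are open, so each $g$ can be taken in $E$. Now apply 0.2.

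*Case 3: $m\geq2$, $\operatorname{char}k_0=q$ and $\operatorname{char}k_1=0$.* Take $i=1$. The residue field $k'$ is 1-local of characteristic $0$, and it lifts to a subfield of $E$.

Let $\chi\in H^1(k')$. Apply 1.1 to $(\chi,s)\in\operatorname{Br}(k'(s))$, prescribing $\chi$ at $0$ and $j\chi$ at $\infty$. Hypothesis a) is clear, and b) is Case 2. This verifies the hypothesis of 3.1. So all unramified characters of $E$ are flexible, and 3.2 applies if $\bar D$ is commutative.

If $\bar D$ is not commutative, then $k'$ is a finite extension of $\mathbb Q_q$ and $\alpha_E$ comes from $k'$. So $S(E)$ is the set of nonzero elements of $H^1(k')$. If $\psi,\psi'$ are linearly independent, local duality gives $g$ with $(\psi,g)=(\psi',g)=\alpha_E$. Since $\dim H^1(k')\geq2$, connectedness follows from 0.2. ∎

**Theorem 5.2.** *Let $q$ be a prime and $k$ an $m$-local field satisfying $(*)$. Let $K$ be an extension of $k$ of transcendence degree at most one. Then every division algebra of degree $q$ with center $K$ is cyclic.*

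*Proof.* An algebra descends to a finitely generated subextension, so we may assume $K/k$ is finitely generated. We induct on $m$. For $m=0$ the result follows from the theorems of Wedderburn and Tsen and from class field theory for global function fields. Let $m\geq1$.

Suppose $E$ is complete for a real valuation extending that of $k$, and $\bar E$ has transcendence degree at most one over $k_{m-1}$. By $(*)$, one of the three cases of 2.1 holds for $E$. Indeed, in mixed characteristic $(0,q)$ we have $m=1$, and $k_0$ is perfect. Let $D/E$ be a division algebra of degree $q$. If $\bar D$ is commutative then $D$ is cyclic by 2.1. Otherwise $\bar D$ is cyclic by induction, and so is $D$.

This proves the theorem when $K/k$ is finite. When $K$ is the function field of a curve, it shows that $S(\hat K_P)$ is nonempty at every nonrigid point $P$.

At a rigid point, $\hat K_P$ is complete discretely valued of equal characteristic, and its residue field is finite over $k$. The same argument applies, using 2.1 a) or b) and the finite case just proved.

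So hypothesis a) of 1.1 holds, and hypothesis b) is 5.1. Therefore $S(K)$ is nonempty, and the algebra is cyclic. ∎

The proof also shows that the cyclic splitting field can be prescribed, among the local cyclic splitting fields, at finitely many closed points of the curve.

**Corollary 5.3.** *Let $k=k_1((t_2))\cdots((t_m))$, where $k_1$ is a nonarchimedean local field, and let $K$ have transcendence degree at most one over $k$. Then every central division algebra of squarefree degree over $K$ is cyclic.*

*Proof.* Condition $(*)$ holds for every prime. The primary components of the algebra are cyclic by 5.2, and a tensor product of cyclic algebras of coprime degrees is cyclic. ∎

The word "squarefree" cannot be omitted, since there are noncrossed products of degree $q^2$ already over $\mathbb Q_p(t)$ [BMT].
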